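\documentclass[10pt,a4paper]{article}
\usepackage{mathptmx,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\calD}{\mathcal D}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calI}{\mathcal I}
\newcommand{\calK}{\mathcal K}
\newcommand{\calM}{\mathcal M}
\newcommand{\calT}{\mathcal T}
\newcommand{\la}{\lambda}
\newcommand{\veps}{\varepsilon}
\newcommand{\gperp}{{[\perp]}}
\newcommand{\gplus}{\,[\dotplus]\,}
\newcommand{\product}{[\cdot\,,\cdot]}
\newcommand{\wh}{\widehat}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ran}{ran}
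\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\begin{center}
{\LARGE\bf Selfadjoint operator pencils without operator roots}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{.6cm}\hrule\vspace*{.4cm}
\noindent{\bf Abstract}

\vspace*{.3cm}\noindent
The equation $Z^2+BZ+C=0$ with selfadjoint coefficients is always solvable in matrices and, by a theorem of Krein and Langer, in a Hilbert space if $C$ is positive and compact. We construct bounded, uniformly positive operators $B$ and $C$ for which it has no bounded solution. More generally, in every degree $m\ge2$ there is a monic operator polynomial with selfadjoint coefficients which is not a product of monic polynomials of lower degree. The examples have real spectrum and resolvent growth of finite order. The group generated by the companion operator may even grow as slowly as any prescribed unbounded function, whereas a bounded group forces a factorization. The main step is the construction of commuting selfadjoint projections in a Krein space all of whose non-zero common invariant subspaces are indefinite.
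\vspace*{.4cm}\hrule

\section*{Introduction}
A {\it selfadjoint pencil} of degree $m\ge2$ is a polynomial
$$
L(\la)=\la^m+\la^{m-1}B_{m-1}+\dots+B_0
$$
whose coefficients are bounded selfadjoint operators in a Hilbert space. We call it {\it factorizable} if it is a product of two monic operator polynomials of positive degree. For $L(\la)=\la^2+\la B+C$ this means that
\begin{equation}\label{e:root}
Z^2+BZ+C=0
\end{equation}
has a bounded solution, an {\it operator root}. For general coefficients, \eqref{e:root} can be unsolvable already in $2\times2$ matrices. For selfadjoint pencils, however, no example without a factorization seems to be known.

The affirmative results begin with the work of M.G.\ Krein and H.\ Langer on damped oscillations \cite{KL}, where \eqref{e:root} is solved for positive compact $C$. Factorizations also exist for strongly damped pencils \cite{L68}, for pencils which are non-negative on the real axis \cite{RR}, for all selfadjoint matrix pencils \cite{L76,GLR}, and under various hypotheses on the real spectrum \cite{LaMM}; see also \cite{M,R}. Most of these results rest on the fact that the companion operator of $L$ is selfadjoint in a Krein space. By \cite{L76}, each of its invariant maximal semidefinite subspaces yields a factorization.

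Apart from compactness (see \cite{AI}), two kinds of conditions are used to find such subspaces: conditions on signs and conditions on growth. Definitizable operators \cite{L71} and operators with spectrum of definite type \cite{LMM} belong to the first kind. The theorem of R.S.\ Phillips \cite{P} that a bounded commutative group of unitary operators in a Krein space has an invariant fundamental decomposition belongs to the second. F.\ Philipp, V.\ Strauss and C.\ Trunk \cite{PST} combined the two. From spectrum of definite type, together with real spectrum and finite order resolvent growth of the imaginary part, they obtained invariant fundamental decompositions for normal operators, and from these operator roots for a class of quadratic pencils. It was shown in \cite{Ph} that for spectral sets of definite type the growth condition can be omitted. This leaves the question whether one may omit the sign condition instead, or both conditions.

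Our main result, Theorem \ref{t:pencil}, gives a negative answer. {\it In every degree $m\ge2$ there is a selfadjoint pencil with uniformly positive coefficients which is not factorizable. In particular, \eqref{e:root} need not have a solution.} The pencil has real spectrum and resolvent growth of finite order. Moreover, given any function $\varphi$ which increases to infinity, we can arrange that its companion operator $\mathcal A$ satisfies $\|e^{is\mathcal A}\|=O(\varphi(|s|))$. Thus boundedness is the exact growth condition on this group which guarantees a factorization. On the way we show that Phillips' theorem is sharp in the same sense: a selfadjoint operator $T$ in a Krein space with $\|e^{isT}\|=O(\varphi(|s|))$ need not have any non-zero semidefinite invariant subspace (Theorem \ref{t:T}).

We use ideas from the recent negative solution of the invariant subspace problem by Claude \cite{Cl}, which we know through \cite{Ba}; see also \cite{T}. From there come the bidiagonal operator of Lemma \ref{l:slots}, the doubling step of Lemma \ref{l:double}, and the approximation of operator fields underlying \eqref{e:key}. We prove the selfadjoint versions that we need. An earlier description of invariant subspaces by functions on a probability space is in \cite{OA}. In contrast to the operators in these works, ours have totally disconnected spectrum and many spectral subspaces, and the task is to control all of their invariant subspaces. To this end we split nilpotent blocks repeatedly along a tree. An invariant subspace then determines a random bit at each node. The construction forces the bits of siblings to be almost independent, and a concentration argument shows that some bits are almost certainly equal to one.

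Sections 1 and 2 contain the finite-dimensional preparations, Section 3 the construction, and Section 4 the application to pencils.

\section{Auxiliary statements on $J$-spaces}
All Hilbert spaces are complex and separable, operators are bounded, and subspaces are closed. A {\it $J$-space} is a Hilbert space with a fixed operator $J=J^*=J^{-1}$ and the Krein space inner product $[x,y]=(Jx,y)$. In a $J$-space the word selfadjoint, the adjoint $b^+$ and the companion $\calM^\gperp$ refer to $\product$. We write $\oplus$ for sums which are orthogonal in both inner products and $[\dotplus]$ for direct sums which are $\product$-orthogonal. Since $\calM^\perp=J\calM^\gperp$, we have
\begin{equation}\label{e:dist}
\dist(x,\calM)=\sup\{|[x,\zeta]|:\zeta\in\calM^\gperp,\ \|\zeta\|\le1\}.
\end{equation}

Let $N$ be a non-degenerate subspace of a finite-dimensional $J$-space and let $G\in L(N)$ be its Gram operator, $[v,u]=(Gv,u)$. With the scalar product $(|G|\cdot,\cdot)$ and the symmetry $\sgn G$, the space $N$ is a $J$-space with unchanged inner product $\product$. We call its norm $\|\cdot\|_N$ {\it intrinsic}. Clearly $\|v\|_N\le\|v\|$.

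\begin{lemma}\label{l:intrinsic}
If $N$ is invariant under $b$ and $b^+$, then $\|b|N\|_N\le\|b\|$.
\end{lemma}
\begin{proof}
Put $b_0=b|N$. As $G^{-1}b_0^*G=b^+|N$, the adjoint of $b_0$ in the intrinsic scalar product is $b_1=(\sgn G)(b^+|N)(\sgn G)$. Hence $\|b_0\|_N^2$ is the spectral radius of $b_1b_0$, which is at most $\|b^+\|\|b\|=\|b\|^2$.
\end{proof}

A {\it block} $(K,t)$ consists of a $J$-space $K$ of finite dimension $d\ge1$ and a selfadjoint nilpotent operator $t$ in $K$ with a cyclic vector $g$. The non-zero vector $t^{d-1}g$ is $\product$-orthogonal to $\ran t$, so that
\begin{equation}\label{e:top}
[t^{d-1}g,g]\ne0.
\end{equation}
We make $K^D$ a $J$-space by $(Jv)_j=Jv_{D-1-j}$, $0\le j<D$.

\begin{lemma}\label{l:slots}
Let $(K,t)$ be a block of dimension $d$ and $\tau>0$. In each of the cases
$$
{\rm(a)}\ \ y_0=\operatorname{diag}(it,0,\dots,0,-it),\qquad
{\rm(b)}\ \ y_0=\operatorname{diag}(0,\dots,0,t,0,\dots,0),
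$$
where in {\rm(b)} the entry $t$ is the middle one, there are $D\ge2d+2$ and a selfadjoint operator $y$ in $K^D$ with the following properties. It commutes with $x=\operatorname{diag}(t,\dots,t)$, we have $\|y-y_0\|\le\tau(1+\|t\|)$ and $y^D=0$, and for some $h$ the vectors $x^jy^kh$, $0\le j<d$, $0\le k<D$, form a basis. Moreover, $v_0=0$ for all $v\in\ran y^d$.
\end{lemma}
\begin{proof}
Put $q(z)=1+z^2$ in case (a) and $q(z)=1-z$ in case (b). Let $p_n$ be the Taylor polynomial of order $d-1$ of $q^{-1/(2n)}$. It is real and tends to $1$ as $n\to\infty$. For large $n$ we therefore have $p_n(z)^n=\prod_{j=1}^r(1-z_jz)$ with $|z_j|\le\tau$, where $r>d$ if we add some $z_j=0$. Let $(\alpha_0,\dots,\alpha_{D-1})$ be the list
$$
(i,z_1,\dots,z_r,\bar z_r,\dots,\bar z_1,-i)\quad\text{or}\quad(z_1,\dots,z_r,1,\bar z_r,\dots,\bar z_1),
$$
respectively. Then $\prod_j(1-\alpha_jz)=q\,p_n^{2n}\equiv1$ modulo $z^d$. Define $(yv)_j=\alpha_jtv_j+\tau v_{j-1}$ with $v_{-1}=0$. This operator is selfadjoint because $\alpha_{D-1-j}=\bar\alpha_j$. As a matrix over the commutative ring $\C[t]$ it has the characteristic polynomial $\prod_j(w-\alpha_jt)=w^D$. Thus $y^D=0$. For $h=(g,0,\dots,0)$ the $k$-th component of $y^kh$ is $\tau^kg$ and the later ones vanish, which gives the basis. Finally, $(y^dv)_0=\alpha_0^dt^dv_0=0$.
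\end{proof}

\begin{lemma}\label{l:deform}
Let $x,y$ be as in Lemma {\rm\ref{l:slots}}, and let $q_s(z,w)$ be either $z^d-sw$ or $\prod_{j=1}^d(z-js)$. For small $s>0$ there are selfadjoint operators $x_s,y_s$ in $K^D$ which are jointly similar to the multiplications by $z$ and $w$ in $\C[z,w]/(q_s,w^D)$ and which tend to $x$ and $y$ as $s\to0$.
\end{lemma}
\begin{proof}
Identify $K^D$ with the span of the monomials $z^jw^k$, $j<d$, $k<D$, by $p\mapsto p(x,y)h$. These monomials form a basis of $\C[z,w]/(q_s,w^D)$. So $K^D$ carries a commutative product $*_s$ whose structure constants are real and continuous in $s\ge0$. Let $\bar p$ be obtained from $p$ by conjugating the coefficients. The functional $\phi(p)=[p(x,y)h,h]$ satisfies $\phi(\bar p)=\overline{\phi(p)}$. Hence $[p,r]_s:=\phi(p*_s\bar r)$ is a Hermitian form for which the $*_s$-multiplications $M_z,M_w$ are symmetric, and $[p,r]_0=[p,r]$. Write $[p,r]_s=[G_sp,r]$, where $G_s=G_s^+\to I$. The binomial series defines a selfadjoint square root $W_s\to I$ of $G_s$, and $[W_sp,W_sr]=[p,r]_s$. Put $x_s=W_sM_zW_s^{-1}$ and $y_s=W_sM_wW_s^{-1}$.
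\end{proof}

For an at most countable set $I$ let $\Omega_I=\{-1,1\}^I$ with the uniform product probability $\PP$. If $K\neq\{0\}$ is a $J$-space, then so is $L^2(\Omega_I;K)$ with $(J\xi)(\omega)=J\xi(-\omega)$, that is,
$$
[\xi,\zeta]=\int[\xi(\omega),\zeta(-\omega)]\,d\omega .
$$
An {\it extension of $K$ over $I$} is a $J$-space of the form $L^2(\Omega_I;K)\oplus X$. For $I=\varnothing$ this is $K\oplus X$. An extension over $I'$ of an extension over $I$ is an extension over the disjoint union of $I$ and $I'$. For an element $\xi$ of an extension, $\xi(\omega)$ denotes the values of its first component, and we put
$$
\theta(\xi,\zeta):=\int\min\{\|\xi(\omega)\|,\|\zeta(-\omega)\|\}\,d\omega\ \le\ \min\{\|\xi\|,\|\zeta\|\}.
$$
A function $a:\Omega_I\to L(K)$ acts on $L^2(\Omega_I;K)$ pointwise.

\begin{definition}
Let $\calM$ be a subspace of an extension of $K$ over $I$. A measurable function $f:\Omega_I\to\{0,1\}$ is a {\it $\beta$-indicator} of $\calM$ if for all $\xi\in\calM$ and $\zeta\in\calM^\gperp$
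$$
\int_{f=0}\|\xi(\omega)\|\,d\omega\le\beta\|\xi\|\quad\text{and}\quad\int_{f=1}\|\zeta(-\omega)\|\,d\omega\le\beta\|\zeta\|.
$$
\end{definition}

\begin{lemma}\label{l:indicator}
{\rm(i)} If $\theta(\xi,\zeta)\le\alpha\le1$ for all $\xi\in\calM$, $\zeta\in\calM^\gperp$ of norm at most one, then $\calM$ has a $3\sqrt\alpha$-indicator.

{\rm(ii)} If $f$ is a $\beta$-indicator and $f'$ a $\beta'$-indicator of $\calM$, then $\PP(f\ne f')\le2(\beta+\beta')$.
\end{lemma}
\begin{proof}
Decompose a constant function of norm one as $\xi_0+J\zeta_0$, where $\xi_0\in\calM$ and $\zeta_0\in\calM^\gperp$ have norm at most one. Then $\|\xi_0(\omega)\|+\|\zeta_0(-\omega)\|\ge1$ almost everywhere. Integration over $\{f=0,f'=1\}$ and $\{f=1,f'=0\}$ gives (ii).

For (i) let $f(\omega)=1$ if and only if $\|\xi_0(\omega)\|\ge1/2$. If $\xi\in\calM$ and $\|\xi\|=1$, then
$$
\int_{f=0}\min\{\|\xi(\omega)\|,1/2\}\,d\omega\le\theta(\xi,\zeta_0)\le\alpha.
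$$
So the part of $\{f=0\}$ on which $\|\xi(\omega)\|>1/2$ has measure at most $2\alpha$, and $\int_{f=0}\|\xi(\omega)\|\,d\omega\le\alpha+\sqrt{2\alpha}\le3\sqrt\alpha$. The second inequality follows in the same way from $\theta(\xi_0,\zeta)\le\alpha$.
\end{proof}

\section{Extension and splitting of nilpotent blocks}
For a block $(K,t)$ let $\calI(t)$ be the set of all operators $t^2p(t)$, $p$ a polynomial, of norm at most one. Here $p$ can be chosen of degree less than $\dim K$ and with coefficients bounded in terms of the block only. We always do so; the approximations below are then uniform on $\calI(t)$. Put
$$
\rho_t(v,u):=\max\{|[av,u]|:a\in\calI(t)\}.
$$

\begin{definition}
A block $(K',t')$ is a {\it $\gamma$-extension} of $(K,t)$ over the finite set $I$ if $K'$ is an extension of $K$ over $I$ and for every $a:\Omega_I\to\calI(t)$ there is $b\in\calI(t')$ with $\|b-a\oplus0\|\le\gamma$.
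\end{definition}

A $\gamma'$-extension of a $\gamma$-extension is a $(\gamma+\gamma')$-extension, as one sees by approximating first for each fixed value of the new coordinates. The condition $\|b\|\le1$ need not be checked when $\gamma$ is arbitrarily small: if $b$ is within $\gamma$ of a contraction, then $b/(1+\gamma)$ is a contraction within $2\gamma$ of it.

\begin{lemma}\label{l:pad}
Let $(K,t)$ be a block and $\ell\ge1$. There are blocks $(K\oplus X,t')$ with $\dim X=2\ell$, $\ker t'^{\,\ell}\subset X$ and $\|t'-t\oplus0\|$ arbitrarily small. In particular, for any $\gamma>0$ there are $\gamma$-extensions over $\varnothing$ of this form. The space $X$ contains a unit vector $e$ with $Je=e$.
\end{lemma}
\begin{proof}
For $\ell=1$ let $X$ have an orthonormal basis $p,q$ with $Jp=q$, and put $e=(p+q)/\sqrt2$ and
$$
t'=(t\oplus0)+\tau\big([\,\cdot\,,q]g+[\,\cdot\,,g]q\big),\qquad\tau>0.
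$$
Then $t'$ is selfadjoint, $t'p=\tau g$, $t'q=0$, and $t'v=tv+\tau[v,g]q$ for $v\in K$. Thus $t'$ is nilpotent. It is cyclic, since $t'^{\,d+1}p=\tau^2[t^{d-1}g,g]q\ne0$ by \eqref{e:top}. Now repeat this step $\ell$ times. If $N$ is $t$-invariant, then $N+\C q$ is $t'$-invariant. Hence the $\ell$ vectors $q$ span an invariant subspace of the final operator $t'$, and the only such subspace of dimension $\ell$ is $\ker t'^{\,\ell}$.
\end{proof}

\begin{lemma}\label{l:double}
For every $\gamma>0$, each block $(K,t)$ has a $\gamma$-extension $(K',t')$ over a one-point set such that
$$
\|v\|,\|u\|\le1,\quad\rho_{t'}(v,u)=0\quad\Longrightarrow\quad\min\{\|v(1)\|,\|u(1)\|\}\le\gamma.
$$
\end{lemma}
\begin{proof}
Use case (a) of Lemma \ref{l:slots}. The space $K'=K^D$ is an extension of $K$ with $v(1)=\sqrt2v_0$ and $v(-1)=\sqrt2v_{D-1}$. Apply Lemma \ref{l:deform} with $q_s=z^d-sw$. Then $t'=x_s$ is cyclic and nilpotent, and $y_s=t'^{\,d}/s$. Given $a(\pm1)=t^2p_\pm(t)\in\calI(t)$, the operator
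$$
b=-\tfrac12p_+(x_s)(y_s^2+ix_sy_s)-\tfrac12p_-(x_s)(y_s^2-ix_sy_s)
$$
belongs to $t'^{\,2}\C[t']$. If $x_s,y_s$ are replaced by $x,y_0$, it becomes $a\oplus0$. The error caused by replacing $y$ with $y_0$ is $O(\tau)$, independently of $D$. So we obtain a $\gamma$-extension by choosing first $\tau$ and then $s$ small.

Let $v,u\ne0$ and write $v=t'^{\,k}p(t')g'$, $u=t'^{\,l}r(t')g'$ with $g'$ cyclic and $p(0)r(0)\ne0$. If $k+l\le dD-3$, then $[t'^{\,dD-1-k-l}v,u]\ne0$ by \eqref{e:top}, and $\rho_{t'}(v,u)>0$. Therefore $\rho_{t'}(v,u)=0$ implies $\max\{k,l\}\ge dD/2-1\ge d^2$. Thus one of $v,u$ lies in $\ran y_s^d\subset\ker y_s^{D-d}$. As $s\to0$, the vectors in the unit ball of this kernel come uniformly close to $\ker y^{D-d}=\ran y^d$, on which the component with index $0$ vanishes.
\end{proof}

In the next two statements a finite-dimensional extension $\wh K=L^2(\Omega_I;K)\oplus X$ is said to be {\it split into $d$ blocks} if we are given a decomposition $\wh K=K_1\gplus\cdots\gplus K_d$, blocks $(K_j,t_j)$ with the intrinsic norms, and orthonormal vectors $e_j\in K_j\cap X$ with $Je_j=e_j$. We denote the corresponding projections by $P_j$ and put $K_S=\sum_{j\in S}K_j$ for $S\subset\{1,\dots,d\}$. Note that $K_S^\gperp=K_{S^c}$.

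\begin{lemma}\label{l:split}
Let $(K,t)$ be a block of dimension $d$ and $\gamma>0$. There is an extension $\wh K=K\oplus X$, split into $d$ blocks, with the following properties.
\begin{enumerate}
\item[{\rm(i)}] For $a\in\calI(t)$ there are $b_j\in\calI(t_j)$ with $\|\sum b_jP_j-a\oplus0\|\le\gamma$.
\item[{\rm(ii)}] For $a\in\calI(t)$ there are scalars $|c_j|\le1$ and a contraction $a'$ in $X$ with $\|\sum c_jP_j-a\oplus a'\|\le\gamma$.
\item[{\rm(iii)}] For $v\in K_S$ the component of $v$ in $K$ is within $\gamma\|v\|$ of $\ker t^{|S|}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use case (b) of Lemma \ref{l:slots} and identify $K$ with the middle summand of $K^D$. Apply Lemma \ref{l:deform} with $q_s=\prod_j(z-js)$. Then $K^D$ is the $\product$-orthogonal sum of the spaces $K_j^0=\ker(x_s-js)$, and $y_s$ is cyclic and nilpotent in each of them. Extend each block $(K_j^0,y_s|K_j^0)$ by Lemma \ref{l:pad} with $\ell=1$ to $(K_j,t_j)$, where $K_j=K_j^0\oplus X_j$ and $e_j\in X_j$. Put $\wh K=K^D\oplus X_1\oplus\dots\oplus X_d$.

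Choose $\tau$, then $s$, and then the perturbations in Lemma \ref{l:pad} small. Then $\wh t=\sum t_jP_j$ is as close to $t\oplus0$ as we wish. For $a=t^2p(t)$ the operator $\wh t^{\,2}p(\wh t\,)$ is therefore close to $a\oplus0$. After rescaling it is a contraction, and Lemma \ref{l:intrinsic} gives (i). For (ii) let $c_j=(js)^2p(js)$. These numbers tend to zero with $s$, and on $K^D$ we have $\sum c_jP_j=x_s^2p(x_s)\to\operatorname{diag}(a,\dots,a)$. Finally, the component $v'\in K^D$ of $v\in K_S$ is annihilated by $\prod_{j\in S}(x_s-js)$. Hence $\|x^{|S|}v'\|=o(1)\|v\|$ as $s\to0$, which implies (iii).
\end{proof}

The following theorem combines the three operations. It is all that Section 3 uses of them. We write $\|(v,u)\|=(\|v\|^2+\|u\|^2)^{1/2}$.

\begin{theorem}\label{t:node}
Let $(K,t)$ be a block, $0<\veps<1/2$, and let $I'\subset I$ be finite sets with $(3/4)^{|I'|}\le\veps/2$. Then there are an extension $\wh K=L^2(\Omega_I;K)\oplus X$, split into some number $d$ of blocks, an integer $\ell$ with $1\le d-2\ell\le\veps\sqrt d$, and a constant $C$ such that the following hold.
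\begin{enumerate}
\item[{\rm(a)}] For every $a:\Omega_I\to\calI(t)$ there are $b_j\in\calI(t_j)$, scalars $|c_j|\le1$ and a contraction $a'$ in $X$ with
$$
\Big\|\sum b_jP_j-a\oplus0\Big\|\le\veps\quad\text{and}\quad\Big\|\sum c_jP_j-a\oplus a'\Big\|\le\veps.
$$
\item[{\rm(b)}] $\theta(v,u)\le\veps\|(v,u)\|+C\big(\sum_j\rho_{t_j}(P_jv,P_ju)\big)^{1/2}$ for all $v,u\in\wh K$.
\item[{\rm(c)}] Each $K_S$ has a $5\sqrt\veps$-indicator $g_S$ which depends only on the coordinates in $I'$. Here $g_S=0$ if $|S|\le\ell$, and $g_S=1$ if $|S|\ge d-\ell$.
\end{enumerate}
\end{theorem}
\begin{proof}
We apply Lemma \ref{l:double} once for each element of $I$, then Lemma \ref{l:pad}, and then Lemma \ref{l:split}. We keep the sum of all errors $\gamma$ below $\veps$, so that (a) holds.

The elements of $I\setminus I'$ are treated first; call the resulting space $K_*$. All later spaces are extensions of $K_*$, and $\theta_*$ denotes the function $\theta$ formed with respect to $K_*$. We shall use the following consequence of compactness and homogeneity. Let $\rho\ge0$ be continuous and homogeneous of degree two in the pair $(v,u)$. If $\theta_*(v,u)<\beta$ whenever $\|(v,u)\|=1$ and $\rho(v,u)=0$, then for some $C$
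\begin{equation}\label{e:sep}
\theta_*(v,u)\le\beta\|(v,u)\|+C\rho(v,u)^{1/2}\quad\text{for all }v,u.
\end{equation}

We claim that after $k$ further doublings the current block $(K',t')$ can be made to satisfy \eqref{e:sep} with $\rho=\rho_{t'}$ and $\beta=(3/4)^k$. For $k=0$ this is trivial. Assume it for $(K',t')$ and double this block to $(K'',t'')$ with error $\gamma$. Let $\|(v,u)\|=1$ and $\rho_{t''}(v,u)=0$. For $\sigma=\pm1$ the pair $(v(\sigma),u(-\sigma))$ in $K'$ has norm at most $\sqrt2$. Using functions $a$ supported at $\sigma$, we see that $\rho_{t'}(v(\sigma),u(-\sigma))\le2\gamma$. By Lemma \ref{l:double}, one of the two pairs contains a vector of norm at most $\gamma$. Therefore
$$
\theta_*(v,u)=\frac12\sum_{\sigma=\pm1}\theta_*(v(\sigma),u(-\sigma))\le\frac\gamma2+\frac12\big(\sqrt2\beta+C\sqrt{2\gamma}\big)<\frac34\beta
$$
if $\gamma$ is small. This proves the claim.

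After all doublings we have a block $(K',t')$ which satisfies \eqref{e:sep} with $\beta=\veps/2$ and some constant $C'$. Choose $\ell\ge1$ so large that $d=\dim K'+2\ell$ satisfies $\dim K'\le\veps\sqrt d$. Apply Lemma \ref{l:pad} with this $\ell$, and then Lemma \ref{l:split}, with a total error $\gamma\le\veps$ such that $C'\sqrt\gamma<\veps/2$. Put $\rho(v,u)=\sum_j\rho_{t_j}(P_jv,P_ju)$. If $\|(v,u)\|=1$ and $\rho(v,u)=0$, then the components $v',u'$ in $K'$ satisfy $\rho_{t'}(v',u')\le\gamma$. Hence $\theta_*(v,u)=\theta_*(v',u')<\veps$. So \eqref{e:sep} holds in $\wh K$ with this $\rho$ and $\beta=\veps$. Since $\theta\le\theta_*$, we obtain (b).

For $v\in K_S$ and $u\in K_{S^c}$ we have $\rho(v,u)=0$. By \eqref{e:sep} and Lemma \ref{l:indicator}, the space $K_S$ has a $5\sqrt\veps$-indicator on $\Omega_{I'}$ with respect to $K_*$. By the Cauchy--Schwarz inequality in the remaining coordinates, it is also one with respect to $K$. If $|S|\le\ell$, then Lemmas \ref{l:pad} and \ref{l:split}(iii) show that the component in $K'$ of any $v\in K_S$ has norm at most $\veps\|v\|$. So we may take $g_S=0$. If $|S|\ge d-\ell$, the same applies to $K_{S^c}$, and we may take $g_S=1$.
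\end{proof}

\section{Operators of slow growth without semidefinite invariant subspaces}
We now iterate Theorem \ref{t:node}.

\begin{theorem}\label{t:proj}
There are a $J$-space $\calH$, a countable commuting family $(E_\nu)$ of selfadjoint projections in $\calH$, and an orthonormal system $(u_{\nu,k})$, $k\in\N$, with $Ju_{\nu,k}=(-1)^ku_{\nu,k}$, such that every subspace $\calM\ne\{0\}$ which is invariant under all $E_\nu$ satisfies
\begin{equation}\label{e:main}
\inf_\nu\ \sup_k\ \dist(u_{\nu,k},\calM)=0.
\end{equation}
In particular, $\calM$ contains both positive and negative vectors.
\end{theorem}
\begin{proof}
The proof has five steps. The first contains the construction. In the second and third we attach to $\calM$ a family of indicators and derive a recursion for them. The last two steps analyze this recursion.

\medskip
{\bf 1. } We define a rooted tree with finite generations $\calT_n$, blocks $(K_\nu,t_\nu)$ at its nodes, and numbers $\veps_n>0$. We write $\beta_n=5\sqrt{\veps_n}$, $|\nu|=n$ for $\nu\in\calT_n$, and $\mu\succeq\nu$ if $\mu$ is $\nu$ or a descendant of $\nu$. At the root $o$ let $K_o=\C$, $J=1$, $t_o=0$ and $\veps_0=1/100$.

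Suppose that $\calT_n$ and $\veps_n$ are given. Choose new, pairwise disjoint finite sets $I_\nu$, $\nu\in\calT_n$, with $(3/4)^{|I_\nu|}\le\veps_n/2$, and let $I^{(n)}$ be their union. Apply Theorem \ref{t:node} to each $(K_\nu,t_\nu)$ with $\veps=\veps_n$, $I=I^{(n)}$ and $I'=I_\nu$. Denote the results by $\wh K_\nu$, $X_\nu$, $d_\nu$, $\ell_\nu$, $g_{\nu,S}$. The $d_\nu$ blocks into which $\wh K_\nu$ is split are indexed by the children $\mu$ of $\nu$, and they come with projections $P_\mu$ and vectors $e_\mu\in K_\mu\cap X_\nu$. This defines $\calT_{n+1}$.

Let $\kappa_{n+1}\ge1$ bound the norms of all these projections $\wh K_\nu\to K_\mu$ and inclusions $K_\mu\to\wh K_\nu$. Let $C_{n+1}$ be an upper bound for $\kappa_1\cdots\kappa_{n+1}$, for $|\calT_{n+1}|$, and for the constants $C$ just obtained from Theorem \ref{t:node}. Only now choose $\veps_{n+1}$, so small that
\begin{equation}\label{e:small}
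C_{n+1}^3\sqrt{\beta_{n+1}}\le\veps_n/2.
\end{equation}
In particular $C_{n+1}^3\beta_{n+1}\le\beta_n/2$, and hence
\begin{equation}\label{e:sum}
\sum_{\mu\succeq\nu}\beta_{|\mu|}\le2\beta_{|\nu|}.
\end{equation}

Let $\Omega_n$ be the product of the spaces $\Omega_{I^{(k)}}$, $k\ge n$. For $\nu\in\calT_n$ consider the $J$-space
$$
\calH_\nu:=L^2(\Omega_n;K_\nu)\oplus\bigoplus_{\mu\succeq\nu}L^2(\Omega_{|\mu|+1};X_\mu)
$$
with norm $\|\cdot\|_\nu$. It is an extension of $K_\nu$. Its first summand and the summand with $\mu=\nu$ together form $L^2(\Omega_{n+1};\wh K_\nu)$, and we denote the component of $\xi\in\calH_\nu$ in this space by $\wh\xi$. The splitting of $\wh K_\nu$ shows that $\calH_\nu$ is the $\product$-orthogonal direct sum of the spaces $\calH_\mu$ belonging to its children.

Put $\calH=\calH_o$ and let $E_\nu$ be the selfadjoint projection in $\calH$ onto $\calH_\nu$. Any two of the spaces $\calH_\nu$ are nested or $\product$-orthogonal, so these projections commute. If $\nu$ is an ancestor of $\mu$, then
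\begin{equation}\label{e:norms}
\|E_\mu\xi\|_\mu\le C_{|\mu|}\|\xi\|_\nu\quad(\xi\in\calH_\nu),\qquad\|\xi\|_\nu\le C_{|\mu|}\|\xi\|_\mu\quad(\xi\in\calH_\mu).
\end{equation}
Let $Q_n$ be the coordinate projection onto the sum of the spaces $L^2(\Omega_{|\mu|+1};X_\mu)$ with $|\mu|\ge n$. Then $Q_n\to0$ strongly. Regard $K_\nu$ as the space of constant functions in $L^2(\Omega_n;K_\nu)$ and put $\calD_n=\sum_{\nu\in\calT_n}K_\nu$. By induction, $\calD_n$ consists of the vectors in $\ker Q_n$ whose components depend only on the coordinates in $I^{(0)},\dots,I^{(n-1)}$. So the spaces $\calD_n$ increase and have dense union.

For $\nu\in\calT_n$, $n\ge1$, enumerate the coordinates of $\Omega_n$ as $\omega_1,\omega_2,\dots$ and put
$$
u_{\nu,k}(\omega):=\omega_1\cdots\omega_k\,e_\nu.
$$
This vector lies in $L^2(\Omega_n;K_\nu)$, and also in the summand $L^2(\Omega_n;X_{\nu'})$ of $\calH$, where $\nu'$ is the parent of $\nu$. Hence the system is orthonormal in $\calH$, and $Ju_{\nu,k}=(-1)^ku_{\nu,k}$. The index set in the theorem is the set of all nodes other than $o$.

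\medskip
{\bf 2. } Let $\calM$ be invariant under all $E_\nu$; then so is $\calM^\gperp$. The companion of $\calM_\nu=E_\nu\calM$ in $\calH_\nu$ is $\calM_\nu'=E_\nu\calM^\gperp$. We show that
\begin{equation}\label{e:key}
\int_{\Omega_n}\rho_{t_\nu}(\xi(\omega),\zeta(-\omega))\,d\omega\le2\veps_n\|\xi\|_\nu\|\zeta\|_\nu\qquad(\nu\in\calT_n,\ \xi\in\calM_\nu,\ \zeta\in\calM_\nu').
\end{equation}
Fix $N$. For $n\le N$ and every $a:\Omega_n\to\calI(t_\nu)$ depending only on the coordinates in $I^{(n)},\dots,I^{(N)}$ we claim that
\begin{equation}\label{e:keyN}
|[(a\oplus0)\xi,\zeta]|\le2\veps_n\|\xi\|_\nu\|\zeta\|_\nu+\|Q_N\xi\|\|Q_N\zeta\|.
\end{equation}
In this step and the next, sums over $\mu$ run over the children of $\nu$.

Let $n=N$. By the second estimate in Theorem \ref{t:node}(a), some operator $\sum c_\mu E_\mu$ in $\calH_\nu$ is within $\veps_N$ of $a\oplus a''$, where $a''$ is a contraction in $Q_N\calH_\nu$. As $[E_\mu\xi,\zeta]=0$, we obtain \eqref{e:keyN}.

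Let $n<N$ and assume \eqref{e:keyN} for $n+1$. Apply the first estimate in Theorem \ref{t:node}(a) for each value of the coordinates in $I^{(n+1)},\dots,I^{(N)}$. This gives functions $b_\mu$ of these coordinates, with values in $\calI(t_\mu)$, such that
\begin{align*}
|[(a\oplus0)\xi,\zeta]|&\le\veps_n\|\xi\|_\nu\|\zeta\|_\nu+\sum_\mu|[(b_\mu\oplus0)E_\mu\xi,E_\mu\zeta]|\\
&\le(\veps_n+2C_{n+1}^3\veps_{n+1})\|\xi\|_\nu\|\zeta\|_\nu+\sum_\mu\|Q_NE_\mu\xi\|\|Q_NE_\mu\zeta\|.
\end{align*}
Since $N\ge n+1$, the vectors $Q_NE_\mu\xi$ are mutually orthogonal with sum $Q_N\xi$, and likewise for $\zeta$. Now \eqref{e:small} and the Cauchy--Schwarz inequality give \eqref{e:keyN}.

Letting $N\to\infty$, we may drop the last term in \eqref{e:keyN} for every $a$ which depends on finitely many coordinates. The supremum of $|[(a\oplus0)\xi,\zeta]|$ over these $a$ equals the integral in \eqref{e:key} for arbitrary $\xi,\zeta\in L^2(\Omega_n;K_\nu)$. Indeed, this is clear if $\xi$ and $\zeta$ depend on finitely many coordinates, and both expressions are continuous. So \eqref{e:key} holds.

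\medskip
{\bf 3. } Let $\xi\in\calM_\nu$ and $\zeta\in\calM'_\nu$ with $\|\xi\|_\nu,\|\zeta\|_\nu\le1$. Apply Theorem \ref{t:node}(b) to $\wh\xi(\omega)$ and $\wh\zeta(-\omega)$ and integrate over $\omega\in\Omega_{n+1}$. With \eqref{e:key} for the children, \eqref{e:norms} and \eqref{e:small} we get
$$
\theta(\xi,\zeta)\le\sqrt2\,\veps_n+C_{n+1}\big(2C_{n+1}^3\veps_{n+1}\big)^{1/2}\le2\veps_n.
$$
By Lemma \ref{l:indicator}, each $\calM_\nu$ has a $\beta_n$-indicator $f_\nu:\Omega_n\to\{0,1\}$ in $\calH_\nu$. For $\omega\in\Omega_{n+1}$ let $S_\nu(\omega)$ be the set of children $\mu$ of $\nu$ with $f_\mu(\omega)=1$, and put
$$
\tilde f_\nu(\eta,\omega):=g_{\nu,S_\nu(\omega)}(\eta),\qquad\eta\in\Omega_{I^{(n)}}.
$$
We check that $\tilde f_\nu$ is a $2\beta_n$-indicator of $\calM_\nu$. For $\xi$ as above write $\wh\xi(\omega)=v(\omega)+r(\omega)$ with
$$
r(\omega)=\sum_\mu(1-f_\mu(\omega))\,(E_\mu\xi)(\omega).
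$$
Then $v(\omega)\in K_{S_\nu(\omega)}$, and in the norm of $\wh K_\nu$ we have $\int\|r(\omega)\|\,d\omega\le C_{n+1}^3\beta_{n+1}\le\beta_n/2$. Theorem \ref{t:node}(c) now gives
$$
\int_{\tilde f_\nu=0}\|\xi(\eta,\omega)\|\,d\eta\,d\omega\le\int\big(\beta_n\|v(\omega)\|+\|r(\omega)\|\big)\,d\omega\le2\beta_n.
$$
The inequality for $\zeta$ follows in the same way, by subtracting $\sum_\mu f_\mu(\omega)(E_\mu\zeta)(-\omega)$ from $\wh\zeta(-\omega)$. By Lemma \ref{l:indicator}(ii),
\begin{equation}\label{e:rec}
\PP(f_\nu\ne\tilde f_\nu)\le6\beta_n.
\end{equation}

\medskip
{\bf 4. } We regard all these functions as random variables on $\Omega_0$ and prove the following statement.
\begin{quote}
$(*)$ Let $F$ be a set of coordinates and $c>0$. Assume that for every $\mu\succeq\nu$ the variable $f_\mu$ agrees, outside an event of probability at most $c\beta_{|\mu|}$, with a function of $S_\mu$ and of coordinates outside $F$. Then $f_\nu$ agrees, outside an event of probability at most $4c\beta_{|\nu|}$, with a $\{0,1\}$-valued function of the coordinates outside $F$.
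\end{quote}
Let $\omega,\omega'$ be independent random points of $\Omega_0$. For $F'\subset F$ let $\omega^{F'}$ have the coordinates of $\omega'$ on $F'$ and those of $\omega$ elsewhere. Let $F'$ be finite. By \eqref{e:sum}, with probability at least $1-4c\beta_{|\nu|}$ all the assumed identities hold both at $\omega$ and at $\omega^{F'}$. For large $|\mu|$ we have $f_\mu(\omega)=f_\mu(\omega^{F'})$, since $f_\mu$ is a function on $\Omega_{|\mu|}$. The identities carry this equality from children to parents. Hence $\PP(f_\nu(\omega)\ne f_\nu(\omega^{F'}))\le4c\beta_{|\nu|}$.

Now let $F'$ increase to $F$. All $\omega^{F'}$ have the same distribution, and $f_\nu$ is a limit in probability of functions of finitely many coordinates. So the bound holds for $F$ as well. Fixing a suitable $\omega'$ by Fubini's theorem, we obtain $(*)$.

The variable $\tilde f_\mu$ is a function of $S_\mu$ and of the coordinates in $I_\mu$. Thus \eqref{e:rec} and $(*)$ give, for each $\nu$, a $\{0,1\}$-valued function $f_\nu'$ of the coordinates in $\bigcup_{\mu\succeq\nu}I_\mu$ with
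\begin{equation}\label{e:indep}
\PP(f_\nu\ne f_\nu')\le24\beta_{|\nu|}.
\end{equation}
For different children of a node these sets of coordinates are disjoint. The corresponding variables $f'_\mu$ are therefore independent.

\medskip
{\bf 5. } Suppose that there is $\delta>0$ such that
\begin{equation}\label{e:hyp}
\PP(f_\nu=1)\le1-2\delta\quad\text{whenever $|\nu|$ is sufficiently large.}
\end{equation}
We show that $\calM=\{0\}$. Let $n=|\nu|$ be large, $d=d_\nu$ and $\ell=\ell_\nu$. From $1\le d-2\ell\le\veps_n\sqrt d$ we get $d\ge\veps_n^{-2}$ and $\ell\ge3d/8$. Let $\Sigma$ be the sum of the variables $f_\mu'$ over the children of $\nu$, let $\bar\Sigma$ be its mean and $\sigma^2$ its variance. By \eqref{e:indep}, the numbers $p_\mu=\PP(f'_\mu=1)$ are at most $1-\delta$. Hence $\delta\bar\Sigma\le\sigma^2\le\bar\Sigma$.

If $\bar\Sigma\le d/4$, Chebyshev's inequality gives $\PP(\Sigma>\ell)\le16/d\le16\veps_n^2$. Otherwise $\sigma^2\ge\delta d/4$. From $|1-p+pe^{is}|^2=1-2p(1-p)(1-\cos s)$ and Fourier inversion we obtain, for every integer $k$,
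$$
\PP(\Sigma=k)\le\frac1{2\pi}\int_{-\pi}^\pi e^{-\sigma^2(1-\cos s)}\,ds\le\frac1\sigma .
$$
Then $\PP(\ell<\Sigma<d-\ell)\le2\veps_n/\sqrt\delta$. In both cases the last probability is at most $\beta_n$ for large $n$.

By \eqref{e:indep} we have $\PP(\Sigma\ne|S_\nu|)\le24\beta_n$. Together with \eqref{e:rec} and Theorem \ref{t:node}(c) this shows that, outside an event of probability at most $31\beta_n$,
$$
f_\nu=1\quad\Longleftrightarrow\quad|S_\nu|>d_\nu/2.
$$
This holds at all nodes of sufficiently large generation. So we can apply $(*)$ with the set of {\it all} coordinates, and $f_\nu$ is constant outside an event of probability at most $124\beta_n$. For large $n$ the constant is $0$, by \eqref{e:hyp}. Hence for $\xi\in\calM$
$$
\int\|(E_\nu\xi)(\omega)\|\,d\omega\le\big(\beta_n+\sqrt{124\beta_n}\big)\|E_\nu\xi\|_\nu\le13\,C_n\sqrt{\beta_n}\,\|\xi\|.
$$
For $v\in\calD_n$ the functions $E_\nu v$, $\nu\in\calT_n$, are constant. Therefore
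$$
|[\xi,v]|\le\sum_{\nu\in\calT_n}|[E_\nu\xi,E_\nu v]|\le13\,C_n^3\sqrt{\beta_n}\,\|\xi\|\|v\|.
$$
Fix $v$ and let $n\to\infty$. By \eqref{e:small} we obtain $[\xi,v]=0$ for a dense set of $v$, and $\xi=0$.

If $\calM\ne\{0\}$, then \eqref{e:hyp} fails for every $\delta$. So there is a sequence of nodes $\nu$ with $n=|\nu|\to\infty$ and $\PP(f_\nu=0)\to0$. The values of $u_{\nu,k}$ have intrinsic norm at most one. By \eqref{e:dist} and the definition of an indicator, the distance from $f_\nu u_{\nu,k}$ to $\calM_\nu$ in $\calH_\nu$ is at most $\beta_n$. In $\calH$ we have $\|(1-f_\nu)u_{\nu,k}\|^2=\PP(f_\nu=0)$. Consequently,
$$
\dist(u_{\nu,k},\calM)\le C_n\beta_n+\PP(f_\nu=0)^{1/2}
$$
for all $k$, and \eqref{e:main} follows.
\end{proof}

From now on let $\varphi:[0,\infty)\to[2,\infty)$ be an arbitrary non-decreasing, unbounded function. We shall use the fact that, for an operator with real spectrum, the resolvents and hence the Riesz projections are norm limits of polynomials in the operator. So they preserve its invariant subspaces.

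\begin{theorem}\label{t:T}
In the space $\calH$ of Theorem {\rm\ref{t:proj}} there is a selfadjoint operator $T$ with $\|T\|\le1$ and real, totally disconnected spectrum such that
$$
\|e^{isT}\|\le\varphi(|s|),\qquad s\in\R,
$$
and every non-zero $T$-invariant subspace satisfies \eqref{e:main}. In particular, $T$ has no non-zero semidefinite invariant subspace.
\end{theorem}
\begin{proof}
Enumerate the projections $E_\nu$ as $F_1,F_2,\dots$. Choose $\tau_k>0$ with $\tau_{k+1}\le\tau_k/3$, $\sum\tau_k\|F_k\|\le1$ and
$$
1+\min\{2,s\tau_k\}\|F_k\|\le\varphi(s)^{2^{-k}},\qquad s\ge0.
$$
The last inequality holds for large $s$ regardless of $\tau_k$, and for the remaining $s$ if $\tau_k$ is small. Put $T=\sum\tau_kF_k$. The growth estimate follows from
$$
e^{isT}=\prod_k\big(I+(e^{is\tau_k}-1)F_k\big).
$$
By Gelfand theory, $\sigma(T)$ is contained in the Cantor set of all sums $\sum\tau_j\delta_j$, $\delta_j\in\{0,1\}$. Such a sum determines its digits $\delta_j$. In the same way, the spectra of $T|\ran F_k$ and $T|\ker F_k$ consist of sums with $\delta_k=1$ and $\delta_k=0$, respectively. They are disjoint, so $F_k$ is a Riesz projection of $T$. Now apply Theorem \ref{t:proj}.
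\end{proof}

\begin{remark}
The operator $U=e^{iT}$ is unitary in the Krein space $\calH$ and satisfies $\|U^n\|\le\varphi(|n|)$ for all integers $n$. By Runge's theorem it has the same invariant subspaces as $T$. Similarly, the operators $I-2E_\nu$ generate a commutative group of unitary involutions which has no non-zero semidefinite invariant subspace, although all its finitely generated subgroups are finite.
\end{remark}

\section{Operator pencils with selfadjoint coefficients}
In this section we pass from $T$ to pencils. For an operator $Y$ from a Hilbert space $\calG$ to a $J$-space $\calK$ define $Y^+$ by $(Y^+x,g)=[x,Yg]$. If $A$ is selfadjoint in $\calK$, we call $(A,Y)$ a {\it standard pair} of degree $m$ if the row $R=(Y,AY,\dots,A^{m-1}Y):\calG^m\to\calK$ is invertible and
\begin{equation}\label{e:mom}
Y^+A^jY=0\quad(0\le j\le m-2),\qquad Y^+A^{m-1}Y=I.
\end{equation}
Then $(A+c,Y)$ is a standard pair for every real $c$. The next lemma is a form of the well-known relation between divisors and invariant subspaces (cf.\ \cite{L76,GLR,R}); we include the proof.

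\begin{lemma}\label{l:pair}
Let $(A,Y)$ be a standard pair of degree $m\ge2$. There is a selfadjoint pencil $L$ of degree $m$ in $\calG$ whose companion operator is similar to $A$ and which satisfies $L(\la)^{-1}=Y^+(\la-A)^{-1}Y$ for $\la\notin\sigma(A)$. If $L$ is factorizable, then there are an $A$-invariant subspace $\calM$ and $c>0$ with
\begin{equation}\label{e:angle}
\dist(Yg,\calM)\ge c\|g\|\quad\text{and}\quad\dist(Yg,\calM^\gperp)\ge c\|g\|,\qquad g\in\calG.
\end{equation}
\end{lemma}
\begin{proof}
Define $B_0,\dots,B_{m-1}$ by $\sum_{j=0}^mA^jYB_j=0$ with $B_m=I$. Then $R^{-1}AR$ is the companion matrix of $L(\la)=\sum\la^jB_j$, with the coefficients in the last column. From $YL(\la)=\sum(\la^j-A^j)YB_j$ and \eqref{e:mom} we get $Y^+(\la-A)^{-1}YL(\la)=I$. So $L(\la)$ is selfadjoint for large real $\la$, and all $B_j$ are selfadjoint. Taking adjoints shows that the left inverse is also a right inverse.

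For a $\calG$-valued polynomial $p=\sum\la^jp_j$ put $\pi(p)=\sum A^jYp_j$. Then $\pi(\la p)=A\pi(p)$ and $\pi(Lp)=0$, and $\pi$ identifies $\calK$ with the polynomials of degree less than $m$. Let $L=L_1L_2$ with monic factors and $0<k=\deg L_1<m$. The set $\calM$ of all vectors $\pi(L_1q)$ is $A$-invariant. Division by $L_2$ shows that it suffices to take $\deg q<m-k$. Thus $\calM$ is the kernel of the bounded projection in $\calK$ which sends a polynomial to its remainder on division by $L_1$. This projection fixes $Yg$, and $Y$ is bounded below, which gives the first inequality in \eqref{e:angle}.

The vector $x=\pi(\la^{m-1-k}L_1g)\in\calM$ depends boundedly on $g$, and $[x,Yg]=\|g\|^2$ by \eqref{e:mom}. Together with \eqref{e:dist} this gives the second inequality.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{t:pencil}
Let $m\ge2$ and let $\varphi:[0,\infty)\to[2,\infty)$ be non-decreasing and unbounded. There are a selfadjoint pencil $L$ of degree $m$ with uniformly positive coefficients in a separable Hilbert space and a constant $c$ such that the following hold.
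\begin{enumerate}
\item[{\rm(i)}] $L$ is not factorizable.
\item[{\rm(ii)}] The companion operator $\mathcal A$ of $L$ satisfies $\|e^{is\mathcal A}\|\le c\,\varphi(|s|)$ for $s\in\R$.
\item[{\rm(iii)}] The spectrum of $L$ is real, and for $0<|\Im\la|<1/2$
$$
\|L(\la)^{-1}\|+\|(\mathcal A-\la)^{-1}\|\le\frac c{|\Im\la|}\log\frac1{|\Im\la|}.
$$
\end{enumerate}
In particular, there are bounded, uniformly positive operators $B$ and $C$ such that $Z^2+BZ+C=0$ has no bounded solution $Z$.
\end{theorem}
\begin{proof}
Decreasing $\varphi$ if necessary, we assume $\varphi(s)\le2+\log(1+s)$. Let $T$ be the operator of Theorem \ref{t:T}. We insert $T$ into the eigenspaces of a diagonal pencil, restore \eqref{e:mom}, and form an orthogonal sum.

\medskip
{\bf 1. } Let $\Gamma$ be the set of pairs $\gamma=(S,l)$, where $S\subset\{0,\dots,2m\}$ has $m$ elements and $l\in\N$. For $p\in S$ put $w_{S,p}=\prod_{q\in S\setminus\{p\}}(p-q)^{-1}$. Let $\calG_0$ have the orthonormal basis $(g_\gamma)$, and let $\calK_0$ have the orthonormal basis $(h_{\gamma,p})$, where $\gamma=(S,l)\in\Gamma$ and $p\in S$. Define
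$$
Jh_{\gamma,p}=(\sgn w_{S,p})h_{\gamma,p},\qquad A_0h_{\gamma,p}=p\,h_{\gamma,p},\qquad Y_0g_\gamma=\sum_{p\in S}|w_{S,p}|^{1/2}h_{\gamma,p}.
$$
Lagrange interpolation gives \eqref{e:mom}. The corresponding row $R_0$ is an orthogonal sum of copies of finitely many invertible matrices of Vandermonde type. So $(A_0,Y_0)$ is a standard pair.

To each $m$-element set $S\subset\{1,\dots,2m-1\}$ and each family $(\nu_p)_{p\in S}$ of indices from Theorem \ref{t:proj} we assign its own element $\gamma=(S,l)$ with even $l$. For $1\le p\le2m-1$ we identify $\ker(A_0-p)$ with $\calH$, as a $J$-space, in such a way that for every assigned $\gamma$ and $p\in S$
\begin{equation}\label{e:match}
h_{\gamma,p}=u_{\nu_p,k}\quad\text{for some }k.
\end{equation}
To see that this is possible, use distinct numbers $k\equiv0$ or $1\pmod4$, according to the sign of $w_{S,p}$. Infinitely many vectors $u_{\nu,k}$ of either sign remain unused. The same holds for the vectors $h_{\gamma,p}$. Indeed, the odd $l$ are not assigned, and both signs of $w_{S,p}$ occur, as one sees by adding either $0$ or $2m$ to a set of $m-1$ points of $\{1,\dots,2m-1\}$ which contains $p$. So the identification extends to the whole spaces.

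Let $\tilde T$ act as $T$ in these $2m-1$ eigenspaces and as $0$ in the other two. It is selfadjoint and commutes with $A_0$. Put $A_\tau=A_0+\tau\tilde T$.

\medskip
{\bf 2. } For small real $\tau$ there is a standard pair $(A_\tau,Y_\tau)$ with $\|Y_\tau-Y_0\|\to0$ as $\tau\to0$. Indeed, let $V$ range over the real Banach space of columns of $m$ selfadjoint operators in $\calG_0$, and put $Y(V)=Y_0+(R_0^+)^{-1}V$. The smooth map
$$
(\tau,V)\mapsto\big(Y(V)^+A_\tau^jY(V)\big)_{j=0}^{m-1}
$$
has values in the same space. Since $R_0^+$ is the column $(Y_0^+A_0^j)_j$, the derivative with respect to $V$ at $(0,0)$ is $V\mapsto2V$. The implicit function theorem gives \eqref{e:mom}, and the row $R$ stays invertible.

\medskip
{\bf 3. } Choose sufficiently small numbers $0<\tau_r\le4^{-r-1}$, $r\ge1$, and put
$$
A=\bigoplus_{r\ge1}\big(A_{\tau_r}+4^{-r}\big),\qquad Y=\bigoplus_{r\ge1}Y_{\tau_r}.
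$$
The rows $R$ of the summands are invertible and converge to $R_0$. Hence $(A,Y)$ is a standard pair. Let $L$ be its pencil. Since $e^{isA_0}$ is an isometry which commutes with $\tilde T$, we have $\|e^{isA}\|\le\varphi(|s|)$. By the Laplace transform, $\sigma(A)$ is real and
$$
\|(A-\la)^{-1}\|\le\int_0^\infty e^{-s|\Im\la|}\varphi(s)\,ds\le\frac{2+\log(1+1/|\Im\la|)}{|\Im\la|}.
$$
This proves (ii) and (iii).

Let $\calM$ be an $A$-invariant subspace. In the $r$-th copy of $\ker(A_0-p)$ the operator $A$ differs from the scalar $p+4^{-r}$ by at most $4^{-r-1}$ in norm. Each of the discs with these centres and radii has positive distance from the union of the others. So the coordinate projections are Riesz projections of $A$, and
$$
\calM=\bigoplus_{r,p}\calM_{r,p},\qquad\calM^\gperp=\bigoplus_{r,p}\calM_{r,p}^\gperp,
$$
where the companions on the right are taken in the summands.

Fix $r$. For $1\le p\le2m-1$ the spaces $\calM_{r,p}$ and $\calM_{r,p}^\gperp$ are $T$-invariant subspaces of $\calH$, and at least one of them is non-zero. Hence one of $\calM$ and $\calM^\gperp$ has non-zero $(r,p)$-components for all $p$ in some $m$-element set $S\subset\{1,\dots,2m-1\}$. By Theorem \ref{t:T} we can choose indices $\nu_p$, $p\in S$, such that all $u_{\nu_p,k}$ are as close to the respective component as we wish. Let $\gamma$ be the element assigned to $S$ and $(\nu_p)$. By \eqref{e:match} we can thus arrange that $Y_0g_\gamma$, placed in the $r$-th summand, is within $1/r$ of $\calM$ or of $\calM^\gperp$.

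Since $\|Y_{\tau_r}-Y_0\|\to0$, the inequalities \eqref{e:angle} cannot both hold. By Lemma \ref{l:pair}, $L$ is not factorizable.

Finally, for large real $b$ all coefficients of $L(\la+b)$ are uniformly positive, and this translation preserves (i)--(iii). For $m=2$, a solution $Z$ of \eqref{e:root} would give the factorization $L(\la)=(\la+B+Z)(\la-Z)$.
\end{proof}

\begin{remark}
In Theorems \ref{t:T} and \ref{t:pencil} the function $\varphi$ cannot be bounded. If $A$ is selfadjoint in a Krein space and the group $e^{isA}$ is bounded, then $A$ has an invariant fundamental decomposition by \cite{P}. If $A$ is the companion operator of a selfadjoint pencil, then the pencil is factorizable by \cite{L76}. In terms of the resolvent, our examples have growth of order $1+\veps$ for every $\veps>0$. We do not know whether real spectrum and growth of order exactly one imply the existence of an operator root.
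\end{remark}

\begin{thebibliography}{99}
\bibitem{AI} T.Ya.\ Azizov and I.S.\ Iokhvidov, {\it Linear Operators in Spaces with an Indefinite Metric}, Wiley, Chichester, 1989.

\bibitem{Ba} C.\ Badea, Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces, arXiv:2612.11974.

\bibitem{Cl} Claude (Anthropic), preprint on the negative solution of the invariant subspace problem in Hilbert space, 2026; reference [4] of \cite{Ba}.

\bibitem{GLR} I.\ Gohberg, P.\ Lancaster and L.\ Rodman, Spectral analysis of selfadjoint matrix polynomials, Ann.\ of Math.\ 112 (1980), 33--71.

\bibitem{KL} M.G.\ Krein and H.\ Langer, On some mathematical principles in the linear theory of damped oscillations of continua I, II, Integral Equations Operator Theory 1 (1978), 364--399, 539--566 (Russian original 1965).

\bibitem{LaMM} P.\ Lancaster, A.\ Markus and V.\ Matsaev, Factorization of selfadjoint operator polynomials, J.\ Operator Theory 35 (1996), 337--348.

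\bibitem{L68} H.\ Langer, \"Uber stark ged\"ampfte Scharen im Hilbertraum, J.\ Math.\ Mech.\ 17 (1968), 685--705.

\bibitem{L71} H.\ Langer, Invariante Teilr\"aume definisierbarer $J$-selbstadjungierter Operatoren, Ann.\ Acad.\ Sci.\ Fenn.\ Ser.\ A I 475 (1971).

\bibitem{L76} H.\ Langer, Factorization of operator pencils, Acta Sci.\ Math.\ (Szeged) 38 (1976), 83--96.

\bibitem{LMM} H.\ Langer, A.\ Markus and V.\ Matsaev, Locally definite operators in indefinite inner product spaces, Math.\ Ann.\ 308 (1997), 405--424.

\bibitem{M} A.S.\ Markus, {\it Introduction to the Spectral Theory of Polynomial Operator Pencils}, Amer.\ Math.\ Soc., Providence, 1988.

\bibitem{OA} OpenAI, Backward intertwiners and a transitive commutant, preprint, 2026, github.com/openai/math.

\bibitem{Ph} F.\ Philipp, Locally definite normal operators in Krein spaces, arXiv:1106.2579.

\bibitem{PST} F.\ Philipp, V.\ Strauss and C.\ Trunk, Local spectral theory for normal operators in Krein spaces, arXiv:1204.1479.

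\bibitem{P} R.S.\ Phillips, The extension of dual subspaces invariant under an algebra, in: Proc.\ Internat.\ Sympos.\ Linear Spaces (Jerusalem, 1960), 1961, 366--398.

\bibitem{R} L.\ Rodman, {\it An Introduction to Operator Polynomials}, Birkh\"auser, Basel, 1989.

\bibitem{RR} M.\ Rosenblum and J.\ Rovnyak, The factorization problem for nonnegative operator valued functions, Bull.\ Amer.\ Math.\ Soc.\ 77 (1971), 287--318.

\bibitem{T} T.\ Tao, A motivated explanation of the negative solution to the invariant subspace problem, arXiv:2612.21477.
\end{thebibliography}
\end{document}
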